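\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}

\def\R{\mathbf{R}}
\def\vol{\mathrm{vol}}
\def\dv{\mathrm{div}\,}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}{Question}

\newenvironment{pf}{\begin{trivlist}\item[]{\bf Proof:\ }}
{\mbox{}\hfill\rule{.08in}{.08in}\end{trivlist}}

\title{Failure of semianalyticity for isoperimetric profiles\\ in dimensions $\geq 8$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}
{\small
ABSTRACT: Grimaldi, Nardulli and Pansu proved that the isoperimetric profile of a compact real analytic Riemannian manifold of dimension at most 7 is semianalytic. We show that this fails on every compact manifold of dimension at least 8, and that it fails for an open set of metrics.
\par\medskip
R\'ESUM\'E : Sur toute vari\'et\'e compacte de dimension au moins 8, on construit un ouvert de m\'etriques dont le profil isop\'erim\'etrique n'est pas semi-analytique.}
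\end{quote}

\section{Introduction}

\subsection{The problem}

In this paper $M$ is a compact connected manifold without boundary, of dimension $n\geq2$. The \emph{isoperimetric profile} $I_g(v)$ of a Riemannian metric $g$ on $M$ is the least perimeter of a subset of volume $v$. As in \cite{GNP}, a set which achieves it is called a \emph{bubble}.

A function is \emph{semianalytic} if its graph is locally described by finitely many analytic equations and inequalities. A bounded semianalytic, or merely subanalytic, function of one variable is given on each side of each point by a convergent series in a fractional power of the variable, see \cite{BM}. For example, $x^{7/3}$ is semianalytic on $[0,1]$, whereas $x^7\log x$ and $x^{\sqrt2}$ are not.

Pansu \cite{P} proved that analytic surfaces have semianalytic profiles. Grimaldi, Nardulli and Pansu \cite{GNP} proved that the profile of an analytic metric is semianalytic near any volume at which all bubbles are smooth, and deduced that it is semianalytic everywhere if $n\leq7$. They asked whether smoothness of bubbles can be dispensed with, and whether bubbles form finitely many analytic families in all dimensions (Questions 3 and 1 of \cite{GNP}).

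\begin{ques}\label{q}
Is the profile of an analytic metric semianalytic in every dimension? If not, is it so at least for a dense set of analytic metrics?
\end{ques}

Singular bubbles were first constructed by Niu \cite{N}. Marshall-Stevens and Niu \cite{MN} obtained them on every $M$ of dimension $\geq8$, see also \cite{MN2}. The metrics in \cite{N,MN} are smooth, and are built with cutoff functions. In the other direction, Marshall-Stevens, Niu and Parise \cite{MNP} proved that if $n=8$ and the volume is fixed, the bubbles of a generic metric are smooth.

\subsection{The results}

We begin with the singularities. When the volume is left free, they cannot be perturbed away.

\begin{thm}\label{sing}
Let $n\geq8$. There is a nonempty set $\mathcal U$ of smooth metrics on $M$, open in the $C^\infty$ topology, with the following property. For each $g\in\mathcal U$ there is a volume $v_g$ at which the bubble is unique and has exactly one singular boundary point. The tangent cone at that point is a quadratic cone.
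\end{thm}

Our main result is that the profile detects this singularity.

\begin{thm}\label{main}
Let $n\geq8$. There is a number $d=d(n)$, and one can choose $\mathcal U$, so that for every $g\in\mathcal U$, no finite linear combination $\pi(x)$ of rational powers of $x$ satisfies
\[
I_g(v_g+x)=\pi(x)+o(x^d)\qquad\text{as }x\to0^+ .
\]
In particular $I_g$ is neither semianalytic nor subanalytic near $v_g$. If $n=8$, then $d=7$, and the germ of $I_g$ at $v_g$ is not definable in any polynomially bounded o-minimal expansion of the real field.
\end{thm}

The obstruction is a logarithm if $n=8$, and an irrational power if $n\geq9$. Since analytic metrics are dense, both parts of Question \ref{q} have a negative answer. Together with \cite{GNP}, this gives the exact range of validity of semianalyticity.

\begin{cor}\label{iff}
Let $M$ be real analytic. All analytic metrics on $M$ have semianalytic profiles if and only if $n\leq7$. If $n\geq8$, the analytic metrics with semianalytic profile are not even $C^\infty$-dense among analytic metrics.
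\end{cor}

It also follows that, for $g\in\mathcal U$, the bubbles of volume close to $v_g$ do not lie in finitely many compact semianalytic families of domains on which volume and perimeter are analytic. Indeed, such families make the profile subanalytic, as explained in \cite{GNP}. A weaker form of piecewise analyticity is not decided here.

\begin{ques}
If $g$ is analytic and $n\geq8$, is $I_g$ analytic outside a finite set, with no condition on its behaviour at the points of that set?
\end{ques}

The proofs borrow several ideas. Singular hypersurfaces are deformed in weighted spaces as in Caffarelli, Hardt and Simon \cite{CHS}, using the low modes of quadratic cones as in Edelen and Spolaor \cite{ES}. They are made stable by a conformal change as in Smale \cite{Sm}. They are turned into bubbles by enlarging the metric elsewhere, a suggestion of Morgan carried out, differently, in \cite{MN}. They are desingularized with the leaves of Hardt and Simon \cite{HS}; compare \cite{W,Sz,BL}. We push this desingularization to high order by matched asymptotics, in the formalism of \cite{Mel,G}, and obtain an expansion whose coefficients depend continuously on the metric. We then exhibit a forbidden term by comparing two metrics which agree to high order along the singular bubble.

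\section{Proof of Theorem \ref{sing}}

From now on $n\geq8$ and $m=n-1$. The mean curvature of a hypersurface with unit normal $\nu$ is $H=\dv\nu$. A normal variation of speed $\phi$ changes $H$ at the rate $-J\phi$, where $J=\Delta+|II|^2+Ric(\nu,\nu)$. Perimeter is denoted by $P$. We write $a\asymp b$ if $a/b$ lies between two positive constants.

\subsection{The cone and its leaves}

Let $p=\lfloor (n-2)/2\rfloor$ and $q=n-2-p$, so that $p,q\geq3$. For $z=(z',z'')\in\R^{p+1}\times\R^{q+1}$, put
\[
|z'|=r\cos\theta,\qquad |z''|=r\sin\theta,\qquad Q=p|z''|^2-q|z'|^2 .
\]
The cone $\mathbf C=\{Q=0\}=\{\theta=\theta_0\}$ is area minimizing. We orient it towards $\{Q>0\}$. Its link $\Gamma$ is a product of two round spheres, and on $\mathbf C$,
\[
J=\partial_r^2+(m-1)r^{-1}\partial_r+r^{-2}(\Delta_\Gamma+m-1).
\]
We shall measure displacements by angles, so the relevant operator is $L_{\mathbf C}u=-rJ(ru)$. If $-\Delta_\Gamma\phi=\mu\phi$, then $r^b\phi$ lies in its kernel exactly when $(b+1)(b+m-1)=\mu-m+1$. Put
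\[
\beta=\sqrt{(m-4)^2-8}\geq1,\qquad \kappa=\frac{m-\beta}{2}\in(2,3].
\]
If $n=8$, then $\kappa=3$. If $n\geq9$, then $\kappa$ is irrational, since $(m-4)^2-8$ is not a square.

The first three eigenvalues $\mu$ are $0$, $m-1$ and $2(m-1)$. Hence the exponents $b$ in $[-\kappa-\beta,0]$ are the following.
\begin{itemize}
\item $b=-\kappa-\beta$ and $b=-\kappa$, with $\phi$ constant.
\item $b=-1$. These solutions correspond bijectively to the translations $\xi\in\R^n$.
\item $b=0$. These correspond bijectively to the infinitesimal rotations $A\in\mathfrak p$, where $\mathfrak p$ is the space of skew matrices exchanging $\R^{p+1}$ and $\R^{q+1}$.
\end{itemize}
Fix $\delta\in(0,1/4)$ such that there is no exponent in $(0,\delta]$.

We use the following result of \cite{HS}, in the form it takes for quadratic cones (see \cite{ES}, Section 2). Each region $\{\pm Q>0\}$ contains a smooth properly embedded minimal hypersurface $S_\pm$, invariant under $O(p+1)\times O(q+1)$, which every ray of the region meets once, transversally. After a dilation, $S_\pm$ is given outside a ball by
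\[
\theta=\theta_0\pm w_\pm(r),\qquad w_\pm(r)=r^{-\kappa}(1+O(r^{-\epsilon}))
\]
for some $\epsilon>0$, with the corresponding bounds on derivatives. We orient $S_\pm$ like $\mathbf C$ at infinity.

\subsection{An initial metric}

Choose a chart of $M$ containing the closed ball $\bar B_4\subset\R^n$. Let $\Omega$ be the domain obtained from $\{Q<0\}\cap B_3$ by rounding off its edge within $\{r>5/2\}$. Both $\Omega$ and $M\setminus\bar\Omega$ are connected, and $\Sigma=\partial\Omega$ is smooth except at $0$. Extend $r$ to a smooth function on $M\setminus\{0\}$, larger than $2$ outside $\bar B_2$. Fix a smooth $\chi:\R\to[0,1]$, equal to $1$ on $(-\infty,1/2]$ and to $0$ on $[1,\infty)$.

\begin{lem}\label{init}
There is a metric $g_1$, Euclidean on $B_2$, such that $\Sigma$ is minimal, $\vol(M\setminus\Omega)>3\vol(\Omega)$, and $J\varphi=-1$ for a positive function $\varphi$ on $\Sigma\setminus\{0\}$ which equals $r^{1-\kappa}-r^2/(3m-1)$ in $B_2$.
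\end{lem}

\begin{pf}
The given expression solves $J\varphi=-1$ on $\mathbf C$. It is positive for $r\leq2$, since $2^{\kappa+1}\leq16<3m-1$. Extend it to a positive function on $\Sigma\setminus\{0\}$, keeping the same formula near $\bar B_2$.

Start with a metric which is Euclidean on $B_4$, and multiply it by $e^{2f}$, where $f$ vanishes on $\Sigma$ and near $\bar B_2$. The induced metric on $\Sigma$ is unchanged, and $H$ increases by $m\partial_\nu f$. So we can make $H$ vanish. A second factor of this kind, with $\partial_\nu f=0$, keeps $H=0$ and changes the potential $|II|^2+Ric(\nu,\nu)$ by $-m\partial_\nu^2f$. So we can make the potential equal to $-(1+\Delta\varphi)/\varphi$. Finally, enlarge the metric away from $\bar\Omega\cup\bar B_2$.
\end{pf}

Choose a smooth vector field $Z$ on $M\setminus\{0\}$, positively transverse to $\Sigma$, with the following properties in $B_2$: it commutes with dilations, it equals $\partial_\theta$ near $\mathbf C$, and it is positively transverse to the dilates of $S_\pm$. It suffices to interpolate between $\partial_\theta$ near $\mathbf C$ and $\pm r\partial_r$ in $\{\pm Q>0\}$. When dealing with $S_\pm$, we extend $Z$ to $\R^n\setminus\{0\}$ by dilations.

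The \emph{graph} of a function $u$ over a hypersurface is obtained by moving each point $z$ along the flow of $Z$ for time $u(z)$. Over a minimal hypersurface, the linearization of $u\mapsto rH(\mathrm{graph}\,u)$ at $0$ is $u\mapsto-rJ(\langle Z,\nu\rangle u)$. We denote it by $L_\Sigma$ for $\Sigma$ with the metric $g_1$, and by $L_S$ for $S=S_\pm$ with the Euclidean metric.

\subsection{Analysis on conical ends}

Compactify $\Sigma\setminus\{0\}$ and $S$ by adding a copy of $\Gamma$ at $\rho=0$, where $\rho=r$ on $\Sigma$ and $\rho=1/r$ on $S$. H\"older spaces $C^{k,\alpha}$ refer to the induced metric multiplied by $r^{-2}$, which has a cylindrical end.

A function $u$, smooth in the interior, is \emph{polyhomogeneous} if it has an expansion
\[
u\sim\sum_{a,l}\rho^a(\log\rho)^l\,u_{a,l}(\omega),\qquad a\in\R,\quad l\in\mathbf N,\quad u_{a,l}\in C^\infty(\Gamma),
\]
which has finitely many terms with $a$ below any given bound, and which can be differentiated any number of times by $\rho\partial_\rho$ and $\partial_\omega$. It has \emph{order} $c$ if only exponents $a\geq c$ occur; logarithms are allowed at $a=c$. A family of such functions is \emph{continuous} if the set of pairs $(a,l)$ can be chosen once and for all, and the coefficients and the weighted remainders vary continuously with all their derivatives.

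Call \emph{roots} the exponents of $\rho$ in the homogeneous solutions of $L_{\mathbf C}u=0$. We need two standard facts, see \cite{LM,Maz,CHS}.
\begin{enumerate}
\item[(F1)] Let $L$ be an elliptic operator whose coefficients differ from those of $L_{\mathbf C}$ by terms of positive order. If $c$ is not a root, $L:\rho^cC^{2,\alpha}\to\rho^cC^{0,\alpha}$ is Fredholm. Its range is the annihilator of the kernel of the formal adjoint in the dual weight. These kernels do not change as long as $c$ does not cross a root.
\item[(F2)] Suppose that $c<c'$ are not roots, and that $u\in\rho^cC^{2,\alpha}$ and $L_{\mathbf C}u\in\rho^{c'}C^{0,\alpha}$ near $\rho=0$. Then $u$ is a sum of homogeneous solutions with roots in $(c,c')$ and of a remainder in $\rho^{c'}C^{2,\alpha}$. These depend linearly and continuously on $(u,L_{\mathbf C}u)$.
\end{enumerate}

\begin{lem}\label{phg}
Let $u\in\rho^cC^{2,\alpha}$. Then $u$ is polyhomogeneous in each of the following cases.
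\begin{enumerate}
\item[(a)] $Lu$ is polyhomogeneous, where $L$ is as in {\rm(F1)} and has polyhomogeneous coefficients. If moreover $Lu$ has order $c'>c$, then either $u$ has order $c'$, or its leading term is a homogeneous solution with root in $[c,c')$.
\item[(b)] $c>0$, and the graph of $u$ over $\mathbf C$ either is minimal near infinity in $\R^n$, or has constant mean curvature near $0$ for a smooth metric which is Euclidean at the point $0$.
\end{enumerate}
If the data and $u\in\rho^cC^{2,\alpha}$ vary continuously, so does the expansion.
\end{lem}

\begin{pf}
Write the equation as $L_{\mathbf C}u=f+\mathcal R(u)$, with $f$ polyhomogeneous. In case (a), $\mathcal R$ is linear with coefficients of positive order. In case (b), $\mathcal R$ is a smooth function of $(\rho,\omega)$ and of the 2-jet $j$ of $u$, and it is $O(\rho|j|+|j|^2)$. So there is a fixed $\epsilon>0$ such that an expansion of $u$ modulo $\rho^{a}C^{2,\alpha}$, with $a\geq c$, gives an expansion of the right hand side modulo $\rho^{a+\epsilon}C^{0,\alpha}$.

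A term $\rho^b(\log\rho)^l\phi(\omega)$ is the image under $L_{\mathbf C}$ of $\rho^b$ times a polynomial in $\log\rho$ with smooth coefficients, by the Fredholm alternative on $\Gamma$. Subtract these particular solutions and apply (F2), decreasing the weight slightly if it is a root. This expands $u$ modulo $\rho^{a+\epsilon/2}C^{2,\alpha}$, and we iterate. Schauder estimates give the same conclusion in every $C^{k,\alpha}$. The exponents produced depend only on the roots and on the exponents of the data, and each step is continuous.
\end{pf}

In particular, $w_\pm$ is polyhomogeneous. Its equation is $L_{\mathbf C}w=O(\rho^{2\kappa})$, and the next root for invariant functions is $\kappa+\beta$. Hence
\begin{equation}\label{w}
w_\pm-\rho^\kappa\ \text{ has order }\kappa+1 .
\end{equation}

\begin{lem}\label{iso}
For $\kappa<c<\kappa+\beta$, both $L_S$ and $L_\Sigma$ are isomorphisms from $r^{-c}C^{2,\alpha}$ to $r^{-c}C^{0,\alpha}$.
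\end{lem}

\begin{pf}
The operator $J$ is symmetric, and duality exchanges $c$ and $m-c$. This preserves the interval $(\kappa,\kappa+\beta)$. By (F1), it suffices to prove injectivity. Let $\phi=O(r^{1-c})$ solve $J\phi=0$.

On $S$, the function $|\langle z,\nu\rangle|\asymp r^{1-\kappa}$ is a positive solution of the same equation. The quotient of $\phi$ by it tends to $0$ at infinity, so it vanishes by the maximum principle.

On $\Sigma$, (F2) shows that $u=\phi/\varphi$ and $r\nabla u$ are bounded. Moreover $\dv(\varphi^2\nabla u)=\varphi u$. Multiply by $u$ and integrate over $\{r>\epsilon\}$. The boundary term is $O(\epsilon^{m-2\kappa})=O(\epsilon^\beta)$. Hence $\int\varphi^2|\nabla u|^2+\varphi u^2=0$, and $u=0$.
\end{pf}

\subsection{Persistence of the singular point}

In this subsection and the next two, $g_*$ is any metric which coincides with $g_1$ in a neighbourhood of $\Sigma$. The metric $g$ ranges over a $C^\infty$ neighbourhood of $g_*$, which we shrink finitely many times.

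\begin{lem}\label{persist}
There are a diffeomorphism $\Theta_g$ of $M$, a number $h_g$, and a polyhomogeneous function $u_g$ of order $\delta$ on $\Sigma$, all continuous in $g$, such that $\Theta_g^*g$ is Euclidean at the point $0$ and the graph of $u_g$ has constant mean curvature $h_g$ for $\Theta_g^*g$. If $g$ is Euclidean at $0$ and $\Sigma$ is minimal for $g$, then $(\Theta_g,h_g,u_g)=(\mathrm{id},0,0)$.
\end{lem}

\begin{pf}
Let $\chi_0$ be a cutoff function, equal to $1$ near $0$ and supported in a ball where $g_*$ is Euclidean. For small $\xi\in\R^n$ and $A\in\mathfrak p$, put
\[
\Theta(z)=z+\chi_0(z)\left(\xi+g(\xi)^{-1/2}e^Az-z\right).
\]
Then $\Theta^*g$ is Euclidean at $0$. Therefore
\[
\Psi_g(u,\xi,A,h)=r\left(H_{\Theta^*g}(\mathrm{graph}\,u)-h\right)
\]
maps a neighbourhood of $0$ in $r^\delta C^{2,\alpha}\times\R^n\times\mathfrak p\times\R$ to $r^\delta C^{0,\alpha}$. It is $C^1$, and it depends continuously on $g$ together with its differential. Also $\Psi_{g_*}(0)=0$.

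Put $\psi_*=\varphi/\langle Z,\nu\rangle$. Then $L_\Sigma\psi_*=r$, and $\psi_*=r^{-\kappa}+O(r)$. The differential of $\Psi_{g_*}$ at $0$ is
\[
(u,\xi,A,h)\mapsto L_\Sigma\left(u+\chi_0\frac{\langle\xi+Az,\nu\rangle}{\langle Z,\nu\rangle}-h\psi_*\right).
\]
By Lemma \ref{iso}, every element of $r^\delta C^{0,\alpha}$ has a unique preimage under $L_\Sigma$ in $r^{-c}C^{2,\alpha}$. The roots between $-c$ and $\delta$ are $-\kappa$, $-1$ and $0$. So by (F2), this preimage can be written in exactly one way as the expression in parentheses. The differential is thus an isomorphism. The implicit function theorem, with its uniqueness statement, and Lemma \ref{phg}(b) conclude the proof.
\end{pf}

The metrics $g$ and $\Theta_g^*g$ have the same profile. From now on we write $g$ for $\Theta_g^*g$, which is still close to $g_*$.

Let $L_g$ be the linearization of $u\mapsto rH_g(\mathrm{graph}\,u)$ at $u_g$. It is close to $L_\Sigma$, and its coefficients differ from those of $L_{\mathbf C}$ by terms of order $\delta$. So Lemma \ref{iso} holds for $L_g$: for one $c$ by perturbation, and then for all $c$ by (F1). With Lemma \ref{phg}(a), we get the following statement.
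\begin{itemize}
\item[$(*)$] Let $\kappa<c<\kappa+1$. If $e$ is polyhomogeneous of order $c$ on $S$, so is $L_S^{-1}e$. If $e$ is polyhomogeneous of order $-c$ on $\Sigma$, so is $L_g^{-1}e$. These solutions are continuous in $(e,g)$.
\end{itemize}
Put $\psi_g=L_g^{-1}r$. By Lemma \ref{phg}(a), there is a constant $k_g$ such that
\begin{equation}\label{psi}
\psi_g-k_gr^{-\kappa}\ \text{ has order }-\kappa+\delta .
\end{equation}
Since $\psi_{g_*}=\psi_*$, we may assume that $k_g>0$ and that $r^\kappa\psi_g$ is positive on the compactification of $\Sigma$.

\subsection{Desingularization}

Let $S=S_+$ and $w=w_+$. Fix $R$ so large that, for $r\geq R$, the leaf $S$ is the graph of $w$ and lies well inside the region where $Z=\partial_\theta$. For small $\lambda>0$, let $S_\lambda\subset M$ be the smooth closed hypersurface which coincides with $\lambda S$ in $B_{1/2}$, and with the graph over $\Sigma$ of
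\[
W=\chi(r)\,w(r/\lambda)
\]
for $r\geq R\lambda$. On this graph, $r$ is evaluated at the base point. Put
\[
\sigma=\lambda/r,\qquad t=\lambda^\kappa/k_g .
\]
We complete the disjoint union of the $S_\lambda$ to a manifold with corners $X$, by allowing $\lambda=0$ in each of three charts:
\begin{itemize}
\item the \emph{inner chart} $(z/\lambda,\lambda)\in S\times[0,\lambda_0]$, where $r<2R\lambda$;
\item the \emph{corner chart} $(r,\sigma,\omega)$, with $\omega\in\Gamma$, where $R\lambda<r<2$;
\item the \emph{outer chart} $(z,\lambda)\in\Sigma\times[0,\lambda_0]$, where $r>1$.
\end{itemize}
The set $\lambda=0$ consists of two faces. The \emph{inner face} $\{r=0\}$ is the compactification of $S$, and the \emph{outer face} $\{\sigma=0\}$ is the compactification of $\Sigma$. The functions $r$ and $\sigma$ are defining functions for them, and $\lambda=r\sigma$. Scale invariant derivatives along $S_\lambda$ are generated in the corner chart by $r\partial_r-\sigma\partial_\sigma$ and $\partial_\omega$. They commute with functions of $\lambda$.

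A function on $X$ is polyhomogeneous if it has a differentiable expansion at each face, with coefficients polyhomogeneous on that face and with remainders that keep their order at the other face (\cite{G}, Definition 2.5). It has \emph{order} $(i,j)$ if its exponents are $\geq i$ at the inner face and $\geq j$ at the outer face. Orders add under products. By Taylor's formula, a smooth function of bounded polyhomogeneous functions is polyhomogeneous.

The same definitions apply to $S_-$, with $W=-\chi(r)w_-(r/\lambda)$ and $t=-\lambda^\kappa/k_g$.

\begin{lem}\label{fol}
Fix $K>1$. There are constants $t_0,C>0$ and, for $g$ near $g_*$, domains $\Omega_t$, $|t|\leq2t_0$, whose boundaries $\Sigma_t$ have the following properties.
\begin{enumerate}
\item $\Sigma_0$ is the graph of $u_g$. For $t\neq0$, $\Sigma_t$ is smooth and is the graph over $S_\lambda$ of a small polyhomogeneous function on $X$, which is continuous in $g$. As $t\to0$, $\Sigma_t$ tends to $\Sigma_0$ in Hausdorff distance, and smoothly away from $0$.
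\item $|H(\Sigma_t)-h_g-t|\leq C|t|^K$.
\item The outward normal speed of $\Sigma_t$ with respect to $t$ is $\asymp r\sigma^\kappa/|t|$. In particular, the $\Sigma_t$ are disjoint and fill $\bar\Omega_{2t_0}\setminus\Omega_{-2t_0}$.
\item If $u_g=0$ and $t>0$, then $Q\asymp r^2\sigma^\kappa$ on $\Sigma_t\cap B_1$.
\end{enumerate}
\end{lem}

\begin{pf}
We treat $t>0$; the other side differs only by signs. For a function $u$ on $X$, put
\[
\mathcal N(u)=r\left(H_g(\text{graph of $u$ over }S_\lambda)-h_g-t\right).
\]
In the inner chart, $\mathcal N(u)+rt$ is a smooth function of the coordinates and of the scale invariant 2-jet of $u$ along $S_\lambda$. In the other two charts the same holds with $W+u$ in place of $u$, and the function does not otherwise involve $\lambda$. Smoothness extends to $r=0$, because the rescaled metric $z\mapsto g(\epsilon z)$ is smooth in $\epsilon\geq0$. At $\epsilon=0$ this metric is Euclidean.

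\medskip\noindent\emph{First approximation.} Put
\[
u_1=\chi(R\sigma)\left(u_g+t\psi_g-\chi(r)\sigma^\kappa\right).
\]
By (\ref{psi}), $u_1-\chi(R\sigma)u_g$ has order $(\delta,\kappa)$. Since $S$ is minimal, $\mathcal N(u_1)$ has order $\delta$ at the inner face. Near the outer face, (\ref{w}) shows that $W+u_1$ equals $u_g+t\psi_g$ up to a term of order $(0,\kappa+1)$. Now the graph of $u_g$ has mean curvature $h_g$, we have $L_g(t\psi_g)=rt$, and quadratic terms have order $2\kappa>\kappa+1$ at the outer face. Hence $\mathcal N(u_1)$ has order $(\delta,\kappa+1)$.

\medskip\noindent\emph{Iteration.} Suppose that $u-u_1$ has order $(\delta,\kappa+1)$, and that $\mathcal N(u)$ has order $(i,j)$, where
\[
i\geq\delta,\qquad j-i=\kappa+1-\delta .
\]
We correct $u$ so as to reach the order $(i+\delta,j+\delta)$. Let $L_u$ be the linearization of $\mathcal N$ at $u$. It commutes with functions of $\lambda$. Its coefficients differ from those of $L_S$ by terms of order $(\delta,0)$ where $r\leq1$, and from those of $L_g$ by terms of order $(0,\delta)$ where $\sigma\leq1/R$. If $v$ has order $(i,j)$, then $\mathcal N(u+v)-\mathcal N(u)-L_uv$ has order $(2i,2j)$.

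Expand at the inner face, and substitute $r=\lambda/\sigma$. Up to a term of order $(i+\delta,j)$, $\mathcal N(u)$ is a finite sum
\[
\sum_{i\leq a<i+\delta}\ \sum_l\lambda^a(\log\lambda)^l\chi(r)\,e_{a,l},
\]
where $e_{a,l}$ is polyhomogeneous on $S$, of order $j-a\in(\kappa+1-2\delta,\kappa+1-\delta]$. By $(*)$, the function
\[
v=-\sum\lambda^a(\log\lambda)^l\chi(r)\,L_S^{-1}e_{a,l}
\]
has order $(i,j)$. The terms coming from $L_u-L_S$, from derivatives of $\chi(r)$, and from the quadratic remainder all have order $(i+\delta,j)$. So $\mathcal N(u+v)$ has order $(i+\delta,j)$.

Next expand $\mathcal N(u+v)$ at the outer face, and substitute $\sigma=\lambda/r$. Up to a term of order $(i+\delta,j+\delta)$, it is a finite sum
\[
\sum_{j\leq b<j+\delta}\ \sum_l\lambda^b(\log\lambda)^l\chi(R\sigma)\,e'_{b,l},
\]
where $e'_{b,l}$ is polyhomogeneous on $\Sigma$, of order $-(b-i-\delta)$. Here $b-i-\delta$ lies in $[\kappa+1-2\delta,\kappa+1-\delta)$. By $(*)$ again,
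\[
v'=-\sum\lambda^b(\log\lambda)^l\chi(R\sigma)\,L_g^{-1}e'_{b,l}
\]
has order $(i+\delta,j)$. The same count shows that $\mathcal N(u+v+v')$ has order $(i+\delta,j+\delta)$.

We stop when $i>\kappa K+1$. Let $\Sigma_t$ be the graph of the resulting $u$. Each of the finitely many steps is continuous in $g$, with exponents independent of $g$. Moreover $u=\chi(R\sigma)u_g+O(\lambda^{\delta/2})$ with all scale invariant derivatives, so $\Sigma_t$ is embedded when $\lambda$ is small and $g$ is close to $g_*$. This proves 1 and 2.

\medskip\noindent\emph{Positivity.} In the corner and outer charts, the function
\[
\sigma^{-\kappa}\left(W+u-\chi(R\sigma)u_g\right)
\]
is bounded and polyhomogeneous. It equals $r^\kappa\psi_g/k_g$ on the outer face and $\sigma^{-\kappa}w(1/\sigma)$ on the inner face. Both are positive. In the inner chart, $Q/r^2$ is positive on $S$. This gives 4 for small $\lambda$.

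In the corner and outer charts, the normal speed with respect to $\log\lambda$ is $\langle Z,\nu\rangle\,\lambda\partial_\lambda(W+u)$. In the inner chart it is $\lambda(\langle z/\lambda,\nu_S\rangle+o(1))$. So its quotient by $r\sigma^\kappa$ is continuous on $X$. On the outer face this quotient is a positive multiple of $r^\kappa\psi_g$. On the inner face it is positive, because $S$ is transverse to rays. It is therefore positive for small $\lambda$, uniformly in $g$, and 3 follows.
\end{pf}

\subsection{Calibration}

Decrease $t_0$ so that $C(2t_0)^{K-1}\leq1/2$. Call a set $E$ \emph{trapped} if $\Omega_{-t_0}\subset E\subset\Omega_{t_0}$. Since $\Sigma_{\pm t_0}$ depends continuously on $g$, there is a fixed neighbourhood $V$ of $\Sigma$ such that every $E$ with $E\Delta\Omega\subset V$ is trapped, for all $g$ near $g_*$.

Let $Y$ be the field of unit normals to the $\Sigma_s$, multiplied by a cutoff function of $s$ with values in $[0,1]$, equal to $1$ for $|s|\leq t_0$ and supported in $|s|<2t_0$. Then $|Y|\leq1$, $Y$ is continuous off $0$ and smooth off $\Sigma_0$, and its pointwise divergence is bounded. The fluxes through $\Sigma_s$ and $\Sigma_{-s}$ have the same limit as $s\to0$, also after multiplying $Y$ by a test function. So this divergence is also the distributional one. By mollification, for every set $E$ of finite perimeter,
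\begin{equation}\label{cal}
\int_E\dv Y\leq P(E),\qquad\text{with equality if }E=\Omega_t,\ |t|\leq t_0 .
\end{equation}
Put $\mathcal E_t(E)=P(E)-(h_g+t)\vol(E)$.

\begin{lem}\label{min}
If $E$ is trapped and $0\leq t\leq t_0$, then $\mathcal E_t(E)\geq\mathcal E_t(\Omega_t)-C't^K$. For $t=0$, equality holds only if $E=\Omega_0$ up to a null set.
\end{lem}

\begin{pf}
By (\ref{cal}),
\[
\mathcal E_t(E)-\mathcal E_t(\Omega_t)\geq\int_{E\setminus\Omega_t}(\dv Y-h_g-t)+\int_{\Omega_t\setminus E}(h_g+t-\dv Y).
\]
On $\Sigma_s$, with $|s|\leq t_0$, we have $|\dv Y-h_g-s|\leq C|s|^K\leq|s|/2$. So both integrands are positive for $s<0$ and for $s>2t$. For $0<s\leq2t$ they are at least $-C(2t)^K$.
\end{pf}

\subsection{From calibrated domains to bubbles}

We now choose $g_*$.

\begin{lem}\label{unique}
There is a metric $g_*$, equal to $g_1$ near $\Sigma$, for which $\Omega$ is the only bubble of its volume.
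\end{lem}

\begin{pf}
Apply the preceding subsections to $g_1$, for which $h_{g_1}=0$ and $\Omega_0=\Omega$. Unmarked volumes and perimeters refer to $g_1$. Put
\[
O_-=\Omega_{-t_0},\qquad O_+=M\setminus\bar\Omega_{t_0},\qquad O=O_-\cup O_+,\qquad T=M\setminus O .
\]
For $t_0$ small, $\vol(T)<\vol(O_-)/2$ and $\vol(O_+)>2\vol(O_-)$. The smooth domains $O_\pm$ are connected, since adding a collar to them gives $\Omega$ and $M\setminus\bar\Omega$. So Poincar\'e's inequality gives, for every $E$,
\begin{equation}\label{poinc}
\min\{\vol(O_\pm\cap E),\vol(O_\pm\setminus E)\}\leq C_1P(E;O_\pm).
\end{equation}

Let $g_*=\eta^2g_1$, where $\eta$ is smooth, $1\leq\eta\leq\Lambda$, $\eta=1$ near $\Sigma$, and $\eta=\Lambda$ on $O$. Let $E$ be a $g_*$-bubble with the same $g_*$-volume as $\Omega$. Then
\[
P(E)+(\Lambda^m-1)P(E;O)\leq P_{g_*}(E)\leq P(\Omega).
\]
For $\Lambda$ large, (\ref{poinc}) shows that $E$ is almost empty or almost full in each of $O_\pm$. The volume constraint gives $|\vol(E\cap O)-\vol(O_-)|\leq\vol(T)$. The only possibility is that $E$ is almost full in $O_-$ and almost empty in $O_+$. Hence $\vol((E\Delta\Omega)\cap O)\leq C_1P(E;O)$.

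On $T$, $\dv Y$ is negative inside $\Omega$ and positive outside $\bar\Omega$. On $O$, it is bounded by a constant $C_2$ independent of $\Lambda$. By (\ref{cal}),
\[
P(E)\geq P(\Omega)+\int_{(E\Delta\Omega)\cap T}|\dv Y|-C_1C_2P(E;O).
\]
If $\Lambda^m-1>C_1C_2$, the last two displayed inequalities force $P(E;O)=0$ and $\vol((E\Delta\Omega)\cap T)=0$. Thus $E=\Omega$.
\end{pf}

From now on $g_*$ is this metric, and $v_*=\vol_{g_*}(\Omega)$.

\begin{lem}\label{trap}
If $g$ is close to $g_*$ and $v$ is close to $v_*$, every $g$-bubble of volume $v$ is trapped.
\end{lem}

\begin{pf}
Let $E_i$ be bubbles for $(g_i,v_i)\to(g_*,v_*)$. By compactness and lower semicontinuity, every subsequence has a further subsequence which converges in $L^1$ to a $g_*$-bubble of volume $v_*$. By Lemma \ref{unique}, $E_i\to\Omega$.

Take two disjoint small balls centred at smooth points of $\Sigma$. In either of them, small changes in the volume of $E_i$ can be compensated at a cost in perimeter which is linear, uniformly in $i$ (\cite{Mag}, Lemma 17.21). So the $E_i$ are almost minimizers of perimeter with uniform constants. Therefore $E_i$ and its complement both fill a fixed fraction of every small ball centred on $\partial E_i$ (\cite{Mag}, Theorem 21.11). With $L^1$ convergence, this gives $E_i\Delta\Omega\subset V$ for large $i$.
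\end{pf}

Put $v_g=\vol_g(\Omega_0)$, which is close to $v_*$. A bubble of volume $v_g$ is trapped, so it equals $\Omega_0$ by Lemma \ref{min} with $t=0$. Its boundary is smooth except at $0$. There its tangent cone is $\mathbf C$, because $u_g$ has positive order. Theorem \ref{sing} thus holds for every sufficiently small open neighbourhood $\mathcal U_0$ of $g_*$.

\section{Proof of Theorem \ref{main}}

If $n=8$, let $N=7$. If $n\geq9$, let $N$ be the least integer such that $N(\kappa-2)>m$. Put
\[
d=\frac{2N+m}{\kappa},\qquad K=d+1 .
\]
Thus $d=7$ if $n=8$, and $d$ is irrational if $n\geq9$. We use the construction of Section 2 with this $K$. For $g\in\mathcal U_0$ and small $t>0$, put
\[
G_g(t)=\mathcal E_t(\Omega_t)-\mathcal E_t(\Omega_0).
\]

\subsection{An expansion of the Legendre transform}

\begin{lem}\label{exp}
There is a finite set of pairs $(a,l)$, with $a\leq d$, and there are continuous functions $c_{a,l}$ on $\mathcal U_0$, such that
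\[
G_g(t)=\sum c_{a,l}(g)\,t^a(\log t)^l+o(t^d)\qquad\text{as }t\to0^+ .
\]
\end{lem}

\begin{pf}
We use the push-forward theorem (\cite{Mel}; \cite{GG}, Theorem 3.2) for the map $\lambda:X\to[0,\lambda_0]$. Consider a density along the fibres which is a polyhomogeneous multiple of $\frac{dr}{r}d\omega$ in the corner chart, and of a smooth density in the other two charts. The theorem states that its integral over $S_\lambda$ is polyhomogeneous in $\lambda$, with exponents determined by those of the density. The coefficients depend continuously on the density. Indeed, they are obtained by integrating finitely many terms of its expansions along $r\sigma=\lambda$, the remainder contributing only convergent integrals and higher order errors.

By Lemma \ref{fol}, this applies to the area element of $\Sigma_t$, and to its product with the normal speed with respect to $\log\lambda$. So $P(\Omega_t)$ and $\lambda\frac{d}{d\lambda}\vol(\Omega_t)$ have expansions in $\lambda$ which are continuous in $g$. Integrate the second one from $0$, and substitute $\lambda=(k_gt)^{1/\kappa}$.
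\end{pf}

By part 3 of Lemma \ref{fol},
\[
\frac{d}{dt}\vol(\Omega_t)\asymp\int_\lambda^1r^{m+1-\kappa}\frac{dr}{r}\asymp1 .
\]
So $0\leq\vol(\Omega_t)-v_g\leq Dt$ for some constant $D$. Define a function which depends only on the profile and on three constants:
\begin{equation}\label{F}
F_g(t)=\inf_{0\leq x\leq Dt}\left(I_g(v_g+x)-I_g(v_g)-(h_g+t)x\right).
\end{equation}

\begin{lem}\label{leg}
$F_g(t)=G_g(t)+O(t^K)$.
\end{lem}

\begin{pf}
We know that $I_g(v_g)=P(\Omega_0)$. Taking $x=\vol(\Omega_t)-v_g$ gives $F_g\leq G_g$. Conversely, let $E$ be a bubble of volume $v_g+x$. It is trapped by Lemma \ref{trap}, and the expression in (\ref{F}) equals $\mathcal E_t(E)-\mathcal E_t(\Omega_0)$. By Lemma \ref{min}, this is at least $G_g(t)-C't^K$.
\end{pf}

\subsection{A coefficient which does not vanish}

Let $c=c_{7,1}$ if $n=8$, and $c=c_{d,0}$ if $n\geq9$, a coefficient absent from Lemma \ref{exp} being read as $0$. We do not compute $c$. Instead, we use a perturbation of the metric which is so flat along $\Sigma$ that its effect is governed by the singular point.

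\begin{lem}\label{nonzero}
The function $c$ is not constant on $\mathcal U_0$.
\end{lem}

\begin{pf}
Let $f=\chi(r)Q^N$, a smooth function on $M$ supported in $\bar B_1$. Fix $\epsilon>0$ so small that
\[
g'=(1+\epsilon f)^{2/m}g_*
\]
lies in $\mathcal U_0$. This metric is Euclidean at $0$, and $\Sigma$ is minimal for it. By Lemma \ref{persist}, both $g_*$ and $g'$ have $\Theta_g=\mathrm{id}$, $h_g=0$ and $\Omega_0=\Omega$. We mark the objects attached to them with a star and a prime. Integrals below refer to $g_*$.

For a smooth domain $E\supset\Omega$, the difference between $\mathcal E'_t(E)-\mathcal E'_t(\Omega)$ and $\mathcal E^*_t(E)-\mathcal E^*_t(\Omega)$ is
\[
\mathcal D_t(E)=\epsilon\int_{\partial E}f-t\int_{E\setminus\Omega}\left((1+\epsilon f)^{n/m}-1\right).
\]
For small $t$, the domains $\Omega_t^*$ and $\Omega'_t$ are trapped for both metrics. Apply Lemma \ref{min} to each metric, using the domain of the other as a competitor. This gives
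\begin{equation}\label{sandwich}
\mathcal D_t(\Omega'_t)-C't^K\leq G_{g'}(t)-G_{g_*}(t)\leq\mathcal D_t(\Omega^*_t)+C't^K .
\end{equation}

Let $\Sigma_t$ be either family. It is a small graph over $S_\lambda$, so its area in a dyadic annulus of radius $r$, with $R\lambda\leq r\leq1$, is $\asymp r^m$. The part where $r\leq R\lambda$ has area $\asymp\lambda^m$, and $r\asymp\lambda$ on it. By part 4 of Lemma \ref{fol},
\[
\int_{\Sigma_t}f\asymp\int_\lambda^1r^{2N}\left(\frac\lambda r\right)^{\kappa N}r^m\frac{dr}{r}=\lambda^{\kappa N}\int_\lambda^1r^{m-N(\kappa-2)}\frac{dr}{r}.
\]
If $n=8$, the exponent $m-N(\kappa-2)$ is zero, and the result is $\lambda^{21}\log(1/\lambda)$. If $n\geq9$, it is negative, and the result is $\asymp\lambda^{2N+m}$. Since $t\asymp\lambda^\kappa$,
\[
\int_{\Sigma_t}f\asymp\ell(t),\qquad\text{where }\ \ell(t)=\begin{cases}t^7\log(1/t)&\text{if }n=8,\\ t^d&\text{if }n\geq9.\end{cases}
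\]
The normal speed of $\Sigma_s$ is $O(1/s)$, so the second term of $\mathcal D_t(\Omega_t)$ is
\[
O\left(t\int_0^t\ell(s)\frac{ds}{s}\right)=O(t\,\ell(t)).
\]
Thus (\ref{sandwich}) gives $G_{g'}(t)-G_{g_*}(t)\asymp\ell(t)$. The leading term in the expansion of this difference must therefore be a nonzero multiple of $\ell(t)$. This means that $c(g')\neq c(g_*)$.
\end{pf}

\subsection{Conclusion}

Let $\mathcal U=\{g\in\mathcal U_0\,|\,c(g)\neq0\}$. It is open by Lemma \ref{exp}, and nonempty by Lemma \ref{nonzero}. Let $g\in\mathcal U$. By Lemma \ref{leg}, $F_g$ has the expansion of Lemma \ref{exp}. This expansion contains the term $t^7\log t$ if $n=8$, and the irrational power $t^d$ if $n\geq9$.

Suppose that $I_g(v_g+x)=\pi(x)+o(x^d)$, where $\pi$ is a finite linear combination of rational powers. Replacing $I_g(v_g+x)$ by $\pi(x)$ in (\ref{F}) changes $F_g$ by $o(t^d)$, and produces a semialgebraic function of $t$. Such a function has an expansion in rational powers of $t$. This contradicts the uniqueness of asymptotic expansions. In particular, $I_g$ is not subanalytic near $v_g$.

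Now let $n=8$, and suppose that the germ of $I_g$ at $v_g$ is definable in a polynomially bounded o-minimal structure. By (\ref{F}), so is the germ of $F_g$ at $0^+$. By a theorem of Miller \cite{Mi}, every nonzero definable germ is equivalent to a constant multiple of a definable power $t^a$. So we can subtract the leading terms of the expansion of $F_g$ one at a time and remain definable, as long as they are pure powers. After finitely many steps the leading term contains a logarithm, which contradicts the same theorem. This completes the proof of Theorem \ref{main}.

Finally, let $M$ be real analytic. It embeds analytically in a Euclidean space \cite{Gr}. A smooth metric on $M$ is the restriction of a smooth ambient symmetric tensor, whose coefficients can be approximated in $C^\infty$ near $M$ by polynomials. Hence analytic metrics are dense, and those which lie in $\mathcal U$ form a nonempty open subset of them. This gives Corollary \ref{iff} for $n\geq8$. The case $n\leq7$ is Corollary 4 of \cite{GNP}.

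\begin{thebibliography}{99}

\bibitem{BL} C. Bellettini and K. Leskas. Smooth approximations for constant-mean-curvature hypersurfaces with isolated singularities. arXiv:2410.05566.

\bibitem{BM} E. Bierstone and P. D. Milman. Semianalytic and subanalytic sets. {\em Publ. Math. IH\'ES}, 67:5--42, 1988.

\bibitem{CHS} L. Caffarelli, R. Hardt and L. Simon. Minimal surfaces with isolated singularities. {\em Manuscripta Math.}, 48:1--18, 1984.

\bibitem{ES} N. Edelen and L. Spolaor. Regularity of minimal surfaces near quadratic cones. {\em Ann. of Math.}, 198(3), 2023. arXiv:1910.00441.

\bibitem{Gr} H. Grauert. On Levi's problem and the imbedding of real-analytic manifolds. {\em Ann. of Math.}, 68:460--472, 1958.

\bibitem{G} D. Grieser. Scales, blow-up and quasimode constructions. arXiv:1607.04171.

\bibitem{GG} D. Grieser and M. J. Gruber. Singular asymptotics lemma and push-forward theorem. arXiv:math/0009161.

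\bibitem{GNP} R. Grimaldi, S. Nardulli and P. Pansu. Semianalyticity of isoperimetric profiles. {\em Differential Geom. Appl.}, 27:393--398, 2009. arXiv:1207.5620.

\bibitem{HS} R. Hardt and L. Simon. Area minimizing hypersurfaces with isolated singularities. {\em J. Reine Angew. Math.}, 362:102--129, 1985.

\bibitem{LM} R. Lockhart and R. McOwen. Elliptic differential operators on noncompact manifolds. {\em Ann. Scuola Norm. Sup. Pisa}, 12:409--447, 1985.

\bibitem{Mag} F. Maggi. {\em Sets of finite perimeter and geometric variational problems}. Cambridge University Press, 2012.

\bibitem{MN} K. Marshall-Stevens and G. Niu. Isoperimetry by stretching. arXiv:2603.12363.

\bibitem{MN2} K. Marshall-Stevens and G. Niu. Isoperimetry of singular CMC hypersurfaces. arXiv:2610.13423.

\bibitem{MNP} K. Marshall-Stevens, G. Niu and D. Parise. Generic regularity of isoperimetric regions in dimension eight. arXiv:2511.03795.

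\bibitem{Maz} R. Mazzeo. Elliptic theory of differential edge operators I. {\em Comm. Partial Differential Equations}, 16:1615--1664, 1991.

\bibitem{Mel} R. B. Melrose. Calculus of conormal distributions on manifolds with corners. {\em Internat. Math. Res. Notices}, 1992(3):51--61.

\bibitem{Mi} C. Miller. Exponentiation is hard to avoid. {\em Proc. Amer. Math. Soc.}, 122:257--259, 1994.

\bibitem{N} G. Niu. Existence of singular isoperimetric regions. arXiv:2302.06910.

\bibitem{P} P. Pansu. Sur la r\'egularit\'e du profil isop\'erim\'etrique des surfaces riemanniennes compactes. {\em Ann. Inst. Fourier}, 48:247--264, 1998.

\bibitem{Sm} N. Smale. Singular homologically area minimizing surfaces of codimension one in Riemannian manifolds. {\em Invent. Math.}, 135:145--183, 1999.

\bibitem{Sz} G. Sz\'ekelyhidi. Minimal hypersurfaces with cylindrical tangent cones. arXiv:2107.14786.

\bibitem{W} Z. Wang. Deformations of singular minimal hypersurfaces I, isolated singularities. arXiv:2011.00548.

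\end{thebibliography}

\noindent Keywords: isoperimetric profile, semianalytic function, minimal cone, Hardt--Simon foliation.

\medskip
\noindent Mathematics Subject Classification: 49Q20, 53C42, 32B20, 03C64.

\end{document}
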